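\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{url}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{Problem}{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Spf}{\operatorname{Spf}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
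\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}

\begin{document}
\title[On local rings without small Cohen-Macaulay modules]
{On local rings without small Cohen-Macaulay modules in positive and mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every prime $p$ and every $d\ge 3$, we construct $d$-dimensional complete normal local domains, both of characteristic $p$ and of mixed characteristic $(0,p)$, that have no small Cohen-Macaulay module. In fact, every complete local domain of dimension at least $3$ and positive residue characteristic has a module-finite extension of this kind. We also give, for every $d\ge3$, normal domains of mixed characteristic that have a small Cohen-Macaulay module but no small Cohen-Macaulay algebra. The bound on $d$ is optimal, and the case $d=3$ answers a problem of Shimomoto and Tavanfar.
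\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(R,\fm)$ be a Noetherian local ring. A nonzero finitely generated $R$-module of depth $\dim R$ is called a \textit{small Cohen-Macaulay module}, and a commutative $R$-algebra which is such a module is called a \textit{small Cohen-Macaulay algebra}. If $R$ is a complete local domain of dimension at most $2$, then its normalization is a small Cohen-Macaulay algebra. The basic question in higher dimension goes back to \cite{Hochster}.

\begin{conjecture}[Hochster]\label{Conj}
A small Cohen-Macaulay module exists over each complete local domain.
\end{conjecture}

Algebras were shown to fail first. Bhatt \cite{Bhatt} found complete normal domains of characteristic $p$ without small Cohen-Macaulay algebras. Shimomoto and Tavanfar \cite[Theorems 1.3 and 1.4]{ST} gave examples of mixed characteristic in each dimension $d\ge4$, and their rings do have small Cohen-Macaulay modules. They asked whether every $3$-dimensional complete normal local domain of mixed characteristic has a small Cohen-Macaulay algebra \cite[Problem 1]{ST}.

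Conjecture \ref{Conj} has recently been disproved in equal characteristic zero. After Anghel's graded counterexamples \cite{Anghel} and an argument proposed by Chen \cite{Chen}, a local counterexample appeared in \cite{OpenAI}; see the survey \cite{Survey}. Anghel and Chindea \cite{AC1,AC2} obtained counterexamples of mixed characteristic in every dimension $d\ge4$, by placing a $3$-dimensional singularity of characteristic zero in the generic fiber. These results rest on Bogomolov's inequality, and the obstruction excludes even lim Cohen-Macaulay sequences. It has no counterpart in characteristic $p$, where $F$-finite local rings always have such sequences \cite{BHM}. To our knowledge, the conjecture has remained open in characteristic $p$ in every dimension $d\ge 3$, and in mixed characteristic in dimension $3$. Our main result disproves it in all of these cases.

\begin{theorem}\label{Main}
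Let $B$ be a complete local domain of dimension $d\ge3$ whose residue field has characteristic $p>0$. Then $B$ has a module-finite normal local domain extension that admits no small Cohen-Macaulay module.

In particular, for every algebraically closed field $k$ of characteristic $p$ and every $d\ge3$, there are $d$-dimensional complete normal local domains with residue field $k$ and without small Cohen-Macaulay modules, both in characteristic $p$ and in mixed characteristic.
\end{theorem}

This strengthens \cite[Proposition 1.5(2)]{ST}, which excludes algebras in mixed characteristic for $d\ge4$. The main work is to construct one $3$-dimensional isolated singularity of characteristic $p$ (Theorem \ref{CharP}). It is an analogue of a Hilbert modular cusp, with the torus replaced by $\mathbb{G}_a^3$ and the units of a cubic number field replaced by those of $\F_p[u,u^{-1},(u-1)^{-1}]$.

The Frobenius morphism of the punctured spectrum of this singularity is a torsor under a unipotent group scheme, so Frobenius pullback preserves small Cohen-Macaulay modules. If there were such a module, there would therefore be one that is periodic under Frobenius. On that module the Cartier operator is surjective, and every element killed by one of its powers is a sum of derivatives. Derivatives are small for a certain valuation, and this gives a contradiction once the value group has been refined by a tame cover (Theorem \ref{Criterion}). An approximation argument then carries the example to mixed characteristic without raising the dimension.

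Our second result extends the existence theorem of \cite{ST}, in which modules exist and algebras do not, to the optimal range of dimensions.

\begin{theorem}\label{Algebra}
Let $(V,\pi,k)$ be a complete discrete valuation ring of mixed characteristic with $k$ algebraically closed, and let $d\ge3$. There is a $d$-dimensional complete normal local domain, flat over $V$ and with residue field $k$, that admits a small Cohen-Macaulay module of rank one but no small Cohen-Macaulay algebra. For $d=3$, it can be chosen to have an isolated singularity.
\end{theorem}

Section \ref{SectionCriterion} proves the criterion for non-existence, and Section \ref{SectionExamples} contains the constructions. We write $F$ for the absolute Frobenius. We use Kunz's theorems \cite{Kunz1,Kunz2} without further mention: a Noetherian ring of characteristic $p$ is regular if $F$ is flat, and excellent if $F$ is finite.

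\section{Failure of the Cohen-Macaulay property for small modules}\label{SectionCriterion}

\subsection{Some facts concerning unipotent torsors}
Let $R$ be a $3$-dimensional complete normal local domain whose punctured spectrum $U$ is regular. Restriction to $U$ and $H^0(U,-)$ identify the small Cohen-Macaulay $R$-modules with the nonzero vector bundles $\cM$ on $U$ such that $H^1(U,\cM)=0$.

For $e\ge1$, consider the group scheme
$$
G_e:=\alpha_{p^e}^3=\Spec\F_p[T_1,T_2,T_3]/(T_1^{p^e},T_2^{p^e},T_3^{p^e}).
$$
Its representations are the modules over the dual algebra $\cD_e$. Let $\partial_\beta$, for integer vectors $\beta\in[0,p^e)^3$, be the basis of $\cD_e$ dual to the monomials $T^\beta$. The ring $\cD_e$ is commutative, Artinian, local and Gorenstein. Its maximal ideal is spanned by the $\partial_\beta$ with $\beta\ne0$, and its socle by $\partial^{[e]}:=\partial_{(p^e-1,p^e-1,p^e-1)}$.

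We call $x_1,x_2,x_3$ a \textit{$p$-basis} of an $\F_p$-algebra $B$ if $F_*B$ is a free $B$-module with basis $x^\beta$, $\beta\in[0,p)^3$. In that case $x_i\mapsto x_i+T_i$ defines a $B^{p^e}$-linear action of $G_e$, for which $F^e:\Spec B\to\Spec B$ is a torsor. The $\partial_\beta$ act as the Hasse derivatives. A homomorphism between two such rings is $G_e$-equivariant if it sends each $x_i$ to the sum of $x_i$ and a $p^e$-th power.

The next lemma is a version of the classical relation between the depth of modular invariants and group cohomology (cf.\ \cite{Fogarty}).

\begin{lemma}\label{Unipotent}
Let $\cM$ be a vector bundle on a Noetherian $\F_p$-scheme $U$ with $H^1(U,\cM)=0$. Let $f:U'\to U$ be a torsor under $G$, where $G$ is a finite $p$-group or $G=G_e$.
\begin{enumerate}[(i)]
\item We have $H^1(U',f^*\cM)=0$.
\item If $G=G_e$ and $M':=H^0(U',f^*\cM)$, then $\partial^{[e]}:M'\to M'$ has image $H^0(U,\cM)$ and kernel $\sum_{\beta\ne0}\partial_\beta M'$.
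\end{enumerate}
\end{lemma}

\begin{proof}
For a finite-dimensional representation $Q$ of $G$ over $\F_p$, let $\cW_Q:=(f_*\cO_{U'}\otimes Q)^G$. By descent, $Q\mapsto\cW_Q$ is exact. All composition factors of $Q$ are trivial, so $\cW_Q$ is an iterated extension of copies of $\cO_U$, and $H^1(U,\cM\otimes\cW_Q)=0$. The regular representation gives (i).

In the situation of (ii), it follows that $Q\mapsto H^0(U,\cM\otimes\cW_Q)=\Hom_{\cD_e}(Q^\vee,M')$ is exact. By Baer's criterion $M'$ is an injective $\cD_e$-module, hence a free one. On a free module, the image of $\partial^{[e]}$ is the space of invariants, and its kernel is as stated. The invariants of $M'$ are $H^0(U,\cM)$.
\end{proof}

The lifting argument in the following proof is standard over Cohen-Macaulay rings (cf.\ \cite[Chapter 6]{Yoshino}).

\begin{lemma}\label{Finite}
Let $R$ be a $3$-dimensional complete local domain of characteristic $p$ with a finite residue field and an isolated singularity. Then $R$ has only finitely many small Cohen-Macaulay modules of each rank, up to isomorphism.
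\end{lemma}

\begin{proof}
Choose a subring $A=\F_p[[z_1,z_2,z_3]]$ over which $R$ is finite. The modules in question are $A$-free of a fixed rank $n$, so they are given by $A$-algebra homomorphisms $R\to\Mat_n(A)$. These homomorphisms form a compact space, and it suffices to show that each isomorphism class is open.

Fix such a module $M$. It is locally free on the punctured spectrum, so for some $j\ge1$ the elements $f_i:=z_i^j$ kill the class of a presentation $0\to M_1\to R^m\to M\to0$. Hence they kill $\Ext^1_R(M,-)$. Suppose that $f_i$ is a nonzerodivisor on a module $Q$, and let $M\to Q/f_i^2Q$ be a homomorphism. Its reduction $M\to Q/f_iQ$ lifts to $Q$, because the obstruction lies in $f_i\Ext^1_R(M,Q)=0$.

Let $M'$ be given by a homomorphism congruent to that of $M$ modulo $(f_1^2,f_2^2,f_3^2)$. Start from the surjection $M\to M'/(f_1^2,f_2^2,f_3^2)M'$, and apply the last observation to $Q=M'/(f_1^2,f_2^2)M'$, $M'/f_1^2M'$ and $M'$ in turn. We get a map $M\to M'$ that is surjective modulo the maximal ideal. It is an isomorphism, since both modules are $A$-free of rank $n$.
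\end{proof}

\subsection{A criterion for non-existence}
Fix positive real numbers $w_1,w_2,w_3$ that are linearly independent over $\Q$. Let $K$ be the field of series
$$
f=\sum_{m\in\Z_{(p)}^3}c_mx^m\qquad(c_m\in\overline{\F}_p)
$$
having only finitely many nonzero terms with $\langle m,w\rangle$ above any given bound. A nonzero series has a unique \textit{leading monomial} $x^m$, the one with largest $\langle m,w\rangle$. We denote this number by $\deg f$, and put $\deg0=-\infty$. The field $K$ is complete for the valuation $-\deg$. Its residue field is algebraically closed, and its value group is divisible by every prime other than $p$. So its absolute Galois group is a pro-$p$ group. The elements $x_1,x_2,x_3$ are a $p$-basis of $K$, and $\partial_\beta x^m=\binom m\beta x^{m-\beta}$.

\begin{definition}\label{Tower}
An \textit{additive tower} is a chain of subrings $R_1\subset R_2\subset\cdots\subset K$ with the following properties for each $e$. Here $U_e$ denotes the punctured spectrum of $R_e$.
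\begin{enumerate}[(a)]
\item $R_e$ is a $3$-dimensional complete normal local domain with finite residue field. It is finite over $R_1$, and the elements of its maximal ideal have negative degree.
\item $U_e\to U_1$ is a torsor under a finite $p$-group.
\item $R_e$ is stable under the action of $G_e$ on $K$, and $F^e:U_e\to U_e$ is a torsor for this action.
\end{enumerate}
Let $\Sigma$ be the semigroup of all $n$ such that $x^{-n}$ is the leading monomial of an element of $R_1$, and put
$$
\Delta:=\{\nu\in\operatorname{int}(\R_{\ge0}\Sigma):\langle\nu,w\rangle<\min_iw_i\}\subset\R^3,
$$
where $\R_{\ge0}\Sigma$ is the convex cone spanned by $\Sigma$.
\end{definition}

By (a), all elements of $R_e$ have degree at most $0$. By (c), each $U_e$ is regular.

\begin{theorem}\label{Criterion}
Let $(R_e)$ be an additive tower. Suppose that $\Sigma$ generates the group $L=\ell^{-1}\Z^3$ for an integer $\ell$ prime to $p$, and that $\Delta+L=\R^3$. Then $R_1$ admits no small Cohen-Macaulay module.
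\end{theorem}

\begin{proof}
Suppose that $\cM$ is a nonzero vector bundle on $U_1$ with $H^1(U_1,\cM)=0$.

\textbf{Step 1: A periodic bundle.} By Lemma \ref{Unipotent}(i), applied repeatedly to $F:U_1\to U_1$, we have $H^1(U_1,F^{e*}\cM)=0$ for all $e$. By Lemma \ref{Finite}, two of these bundles are isomorphic (cf.\ the argument of Lange and Stuhler \cite{LS}). So there are a nonzero vector bundle $\cN$ with $H^1(U_1,\cN)=0$, an integer $r\ge1$, and an isomorphism $F^{r*}\cN\cong\cN$, which we fix. Put $q:=p^r$.

Let $N_K$ be the pullback of $\cN$ to $\Spec K$. The isomorphism gives a $q$-linear map $\Phi:N_K\to N_K$ that takes bases to bases. For $h\ge1$, put
$$
N_h:=H^0(U_{rh},\cN|_{U_{rh}})\subset N_K.
$$
This is a finite $R_{rh}$-module which contains $N:=N_1$ and spans $N_K$.

\textbf{Step 2: The Cartier operator.} Define $C:K\to K$ by $C(f)^p=\partial^{[1]}f$. By Lucas' theorem, $C^e(f)^{p^e}=\partial^{[e]}f$, and
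\begin{equation}\label{Cartier}
x_1x_2x_3\,C^e\Big(\frac{\sum c_mx^m}{x_1x_2x_3}\Big)=\sum_{m\in p^e\Z_{(p)}^3}c_m^{1/p^e}x^{m/p^e}.
\end{equation}
Since $N_K=K\otimes_{K^{q^h}}\Phi^h(N_K)$, we can define additive operators on $N_K$ by
$$
\kappa(f\,\Phi s):=C^r(f)\,s,\qquad\partial_\beta(f\,\Phi^hs):=\partial_\beta(f)\,\Phi^hs\quad(\beta\in[0,q^h)^3),
$$
where $f\in K$ and $s\in N_K$. They satisfy $\kappa(f^qs)=f\kappa(s)$ and $\Phi^h\kappa^h=\partial^{[rh]}$.

By Definition \ref{Tower}(b) and Lemma \ref{Unipotent}(i), we have $H^1(U_{rh},\cN|_{U_{rh}})=0$. So Lemma \ref{Unipotent}(ii) applies to the torsor $F^{rh}:U_{rh}\to U_{rh}$. Under $F^{rh*}\cN\cong\cN$, the module $M'$ of that lemma becomes $N_h$ with the operators $\partial_\beta$, and its invariants become $\Phi^h(N_h)$. As $\Phi$ is injective, we get
\begin{equation}\label{Exact}
\kappa^h(N_h)=N_h,\qquad N_h\cap\ker\kappa^h=\sum_{\beta\ne0}\partial_\beta N_h.
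\end{equation}

\textbf{Step 3: Nilpotent elements are small.} There is a nonzero $K$-linear map $\varepsilon:N_K\to K$ with $\varepsilon(\Phi s)=\varepsilon(s)^q$. Indeed, in a basis this condition reads $z_i^q=\sum_ja_{ij}z_j$ with $(a_{ij})$ invertible. These equations define a finite \'etale $K$-scheme of degree $q^{\dim N_K}$, so their solutions in $K^{\mathrm{sep}}$ form a nonzero finite $\F_p$-vector space. The Galois group is pro-$p$, so it fixes a nonzero solution.

Put $\lambda(s):=x_1x_2x_3\,\varepsilon(s)$. We have $\varepsilon\kappa=C^r\varepsilon$ and $\varepsilon\partial_\beta=\partial_\beta\varepsilon$. Hence $\lambda(\kappa^hs)$ is computed from $\lambda(s)$ by (\ref{Cartier}), and
$$
\deg\lambda(\kappa^hs)\le q^{-h}\deg\lambda(s),\qquad\deg\lambda(\partial_\beta s)\le\deg\lambda(s)-\langle\beta,w\rangle.
$$
The supremum $\delta$ of $\deg\lambda$ on the finite module $N_h$ is finite. The first equality in (\ref{Exact}) gives $\delta\le q^{-h}\delta$, so $\delta\le0$. Let $N_{\mathrm{nil}}\subset N$ be the set of elements killed by a power of $\kappa$. The second equality in (\ref{Exact}) now gives
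\begin{equation}\label{Small}
\deg\lambda(s)\le-\min_iw_i\qquad\text{for all }s\in N_{\mathrm{nil}}.
\end{equation}

\textbf{Step 4: Nilpotent elements are abundant.} This is a standard finiteness property of Cartier modules (cf.\ \cite{BB}). Let $\fm$ be the maximal ideal of $R_r$, and put $\mu:=\dim_{\F_p}N/\fm N$. Given $j\ge1$, choose $h$ with $q^h\ge j$. Since $\kappa(N)=N$, the map $\kappa^h:N\to N$ is surjective, and $\kappa^h(\fm^jN)\supset\fm N$. Its kernel lies in $N_{\mathrm{nil}}$. Therefore
\begin{equation}\label{Codim}
\dim_{\F_p}N/(N_{\mathrm{nil}}+\fm^jN)\le\mu\qquad\text{for all }j.
\end{equation}

\textbf{Step 5: The contradiction.} Choose $s_0\in N$ with $\lambda(s_0)\ne0$, and let $x^{-n_0}$ be the leading monomial of $\lambda(s_0)$. By hypothesis there is $\nu\in\Delta\cap(n_0+L)$. It lies in $\Z_{(p)}^3$ and satisfies $0<\langle\nu,w\rangle<\min_iw_i$.

Choose a finitely generated subsemigroup $\Sigma'\subset\Sigma$ that generates $L$ and whose cone has $\nu$ in its interior. Like every affine semigroup, $\Sigma'$ contains a translate of its saturation $L\cap\R_{\ge0}\Sigma'$. There are infinitely many $h$ with $(q^h-1)\nu\in L$, and for all large such $h$ we get $q^h\nu-n_0\in\Sigma$. So for infinitely many $h$ there is $s_h\in R_1s_0$ such that $\lambda(s_h)$ has leading monomial $x^{-q^h\nu}$.

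Take $\mu+1$ of these elements. Choose $j$ so large that every element of $\lambda(\fm^jN)$ has smaller degree than all of the chosen $\lambda(s_h)$. By (\ref{Codim}), some nontrivial $\F_p$-linear combination of the $s_h$ is congruent modulo $\fm^jN$ to an element $s\in N_{\mathrm{nil}}$. The leading monomial of $\lambda(s)$ is $x^{-q^h\nu}$, where $h$ is the least index that occurs in the combination. Then $\kappa^hs\in N_{\mathrm{nil}}$, and (\ref{Cartier}) gives
$$
\deg\lambda(\kappa^hs)=-\langle\nu,w\rangle>-\min_iw_i.
$$
This contradicts (\ref{Small}).
\end{proof}

\section{Constructing complete local domains in positive and mixed characteristic}\label{SectionExamples}

\subsection{An example arising from additive automorphisms of affine space}
We follow the pattern of the toroidal construction of cusp singularities \cite{Tsuchihashi}. As in Mumford's work \cite{Mumford}, we take the quotient of a formal scheme by a discrete group and then algebraize it. The group comes from an action of a ring of functions on $\mathbb{G}_a^3$ by additive polynomials, of the kind studied by Anderson \cite{Anderson}.

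Put
$$
O:=\F_p[u,u^{-1},(u-1)^{-1}],\qquad t:=u+u^{-1}+(u-1)^{-1},
$$
and let $\Gamma_0\cong\Z^2$ be the group of units generated by $u$ and $u-1$. For $0\ne a\in O$, let $d_1(a)$, $d_2(a)$ and $d_3(a)+2$ be the orders of the poles of $a$ at $0$, $1$ and $\infty$, with zeros counted negatively. Thus $d_i(ta)=d_i(a)+1$. For $v\in\R_{>0}^3$, put
$$
\|a\|_v:=\max_i\,v_ip^{d_i(a)},\qquad\|0\|_v:=0.
$$
Let $\gamma\in\Gamma_0$ act on $\R^3$ by $(\gamma v)_i=p^{k_i}v_i$, where $k_1,k_2,k_3$ are the pole orders of $\gamma$. Then $\|\gamma a\|_v=\|a\|_{\gamma v}$, and $(k_i)$ runs through all integer vectors with sum zero. Finally, put
$$
\psi(v):=\min_{\gamma\in\Gamma_0}\sum_i(\gamma v)_i,\qquad\sigma:=\{v\in\R_{\ge0}^3:v_i\le pv_j\text{ for all }i,j\},
$$
and $(a_1,a_2,a_3):=(u-1,\,u,\,u(u-1))$. We have $d_i(a_i)=0$, and $d_i(a_j)=-1$ for $i\ne j$.

\begin{lemma}\label{Fan}
The following assertions hold.
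\begin{enumerate}[(i)]
\item The cones $\gamma\sigma$, $\gamma\in\Gamma_0$, are the maximal domains of linearity of the concave function $\psi$. With their faces, they form a rational polyhedral fan which covers $\R^3_{>0}$ and is locally finite there.
\item The elements $a_1,a_2,a_3$ are an $\F_p[t]$-basis of $O$, and for $0\ne v\in\sigma$ we have $\|\sum_iP_i(t)a_i\|_v=\max_iv_ip^{\deg P_i}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For an integer $k$, we have $p^k-1\ge(p-1)k$ if $k\ge0$, and $p^k-1\ge(p-1)k/p$ if $k\le0$. So $\sum p^{k_i}v_i\ge\sum v_i$ whenever $v\in\sigma$ and $\sum k_i=0$. Conversely, these inequalities for the permutations of $(1,-1,0)$ define $\sigma$. Thus $\sigma$ is the locus where $\psi(v)=\sum v_i$. On a compact subset of $\R^3_{>0}$ only finitely many $\gamma$ can attain the minimum, and (i) follows.

(ii) The inequality $\le$ is clear. Among the indices attaining the maximum, choose $i$ with $\deg P_i$ largest. If $\deg P_j>\deg P_i$, then $j$ also attains the maximum, since $pv_j\ge v_i$. So $\deg P_j\le\deg P_i$ for all $j$, and $d_i(\sum P_ja_j)=\deg P_i$. This proves the formula and the independence of the $a_i$. For $n\ge0$, the $t^ja_i$ with $j\le n$ then span the $(3n+3)$-dimensional space of all $a$ with $d_1(a),d_2(a),d_3(a)\le n$.
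\end{proof}

From now on, a \textit{cone} is a nonzero cone of this fan, and a condition holds \textit{on} a cone if it holds at all of its nonzero points.

Let $S:=\F_p[x_1,x_2,x_3]$. There is a unique additive map $O\to S$, $a\mapsto x_a$, with
$$
x_{a_i}=x_i,\qquad x_{ta}=x_a^p.
$$
The group $\Gamma_0$ acts on $S$ by ring automorphisms with $\gamma(x_a)=x_{\gamma a}$. Given $v\in\R^3_{>0}$, choose $\gamma$ with $\gamma v\in\sigma$. Let $\deg_v$ be the weighted degree on $S$ in the variables $x_{\gamma a_i}$, with weights $\|\gamma a_i\|_v$. By Lemma \ref{Fan}(ii),
$$
\deg_vx_a=\|a\|_v\qquad\text{for all }0\ne a\in O.
$$
So the functions obtained from two choices of $\gamma$ bound each other, and they coincide. We extend $\deg_v$ to $\Frac(S)$, and note that $\deg_v(\gamma f)=\deg_{\gamma v}f$.

Call $a\in O$ \textit{$i$-dominant} on a set of weights if $v_ip^{d_i(a)}>v_jp^{d_j(a)}$ there for both $j\ne i$. Suppose that $a$ and $a'$ are $i$-dominant on the same set, and that $j:=d_i(a')-d_i(a)\ge0$. For a unique $c\in\F_p^\times$ we have $\|a'-ct^ja\|_v<\|a'\|_v$ on that set. Thus
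\begin{equation}\label{Change}
x_{a'}=c\,x_a^{p^j}(1+\eta),\qquad\deg_v\eta<0.
\end{equation}
A \textit{frame} on a cone $\tau$ is a triple $b=(b_1,b_2,b_3)$ such that $b_i$ is $i$-dominant on $\tau$.

Fix a positive integer $\ell$ prime to $p(p-1)$. For a frame $b$ on $\tau$, put
$$
S_b:=S[x_{b_1}^{-1},x_{b_2}^{-1},x_{b_3}^{-1}],\qquad D_b:=S_b[y_1,y_2,y_3]/(y_i^\ell-x_{b_i}).
$$
For $f_n\in S_b$, define
$$
\deg_v\Big(\sum_{n\in[0,\ell)^3}f_ny^n\Big):=\max_n\Big(\deg_vf_n+\sum_in_i\|b_i\|_v/\ell\Big).
$$
Let $B_\tau$ be the completion of $D_b$ for the norm $\exp(\max\{\deg_vf:v\in\tau,\ \psi(v)=1\})$, and let
$$
B_\tau^\circ:=\{f\in B_\tau:\deg_vf\le0\text{ on }\tau\}.
$$
These rings do not depend on the frame. Indeed, (\ref{Change}) shows that the completions of $S_b$ and $S_{b'}$ are the same ring. Over this ring, we identify the extensions obtained from the two $\ell$-th roots by
$$
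x_{a'}^{1/\ell}=c^{1/\ell}\,(x_a^{1/\ell})^{p^j}(1+\eta)^{1/\ell}.
$$
Here $c^{1/\ell}$ is the unique root in $\F_p^\times$, and the last factor is the binomial series. The identifications are isomorphisms because $p\nmid\ell$. They preserve each $\deg_v$, and they are transitive by the uniqueness of these roots. Consequently there are compatible restriction maps $B_\tau\to B_{\tau'}$ for faces $\tau'\subset\tau$, and isomorphisms $\gamma:B_{\gamma\tau}\to B_\tau$ extending the action on $S$.

The elements of $\Gamma_0$ realize every triple $(d_1,d_2,d_3)$ with sum $-2$. For a large even number $h$, choose $b_i$ with $d_i(b_i)=h$ and $d_j(b_i)=-1-h/2$ for $j\ne i$. Then $b$ is a frame on every cone that meets $\sigma\setminus\{0\}$. We fix this $h$ and this $b$. Every cone has a translate of $b$ as a frame. Put $L:=\ell^{-1}\Z^3$.

\begin{lemma}\label{Charts}
Let $\tau$ be a cone, and let $I_\tau:=\{f\in B_\tau:\deg_vf\le-p^h\psi(v)\text{ on }\tau\}$.
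\begin{enumerate}[(i)]
\item $B_\tau^\circ$ is an $F$-finite Noetherian normal domain, and $I_\tau$ is a principal ideal $(\varpi)$. The ring $B_\tau^\circ$ is $\varpi$-adically complete, $B_\tau^\circ/\varpi$ is of finite type over $\F_p$, and $B_\tau=B_\tau^\circ[1/\varpi]$.
\item The elements $x_1,x_2,x_3$ are a $p$-basis of $B_\tau$.
\item Put $\fX_\tau:=\Spf B_\tau^\circ$ and $\fX_{\{0\}}:=\emptyset$. For faces $\tau',\tau''$ of $\tau$, the map $\fX_{\tau'}\to\fX_\tau$ is an open immersion, and $\fX_{\tau'}\cap\fX_{\tau''}=\fX_{\tau'\cap\tau''}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Using the action of $\Gamma_0$, we may assume that $\tau\subset\sigma$. Each $m\in L$ is uniquely of the form $\beta+p^hn/\ell$ with integer vectors $\beta\in[0,p^h)^3$ and $n\in\Z^3$. Put $X^m:=x^\beta y^n$. On the interior of $\sigma$ the element $a_i$ is $i$-dominant, so by (\ref{Change}) the polynomial $x_{b_i}$ has leading monomial $x_i^{p^h}$ there. Hence $S$ is free over $\F_p[x_{b_1},x_{b_2},x_{b_3}]$ with basis $x^\beta$, and the $X^m$ form an $\F_p$-basis of $D_b$.

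Let $v$ be an interior point of $\sigma$ with coordinates independent over $\Q$. Then $D_b$ embeds in the field $K$ formed with the weights $v$, in such a way that $X^m$ has leading monomial $x^m$. Thus
\begin{equation}\label{Orthogonal}
\deg_v\Big(\sum c_mX^m\Big)=\max_{c_m\ne0}\langle m,v\rangle,\qquad\deg_v(fg)=\deg_vf+\deg_vg.
\end{equation}
By continuity in $v$, both formulas hold on all of $\sigma$. They extend to the completions, so $B_\tau$ is a domain.

Let $D_\tau^\circ\subset D_b$ be the subring spanned by the $X^m$ with $\langle m,\cdot\rangle\le0$ on $\tau$. By Gordan's lemma, the monomials $y^n$ in $D_\tau^\circ$ span a finitely generated algebra, over which $D_\tau^\circ$ is finite. The element $\varpi:=(x_{b_1}x_{b_2}x_{b_3})^{-1}$ has degree $-p^h\psi$ on $\sigma$. So $D_b=D_\tau^\circ[1/\varpi]$, the ring $B_\tau^\circ$ is the $\varpi$-adic completion of $D_\tau^\circ$, and $I_\tau=(\varpi)$.

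Since $D_\tau^\circ$ is $F$-finite, we have $F_*B_\tau^\circ=F_*D_\tau^\circ\otimes_{D_\tau^\circ}B_\tau^\circ$. As $D_b$ is \'etale over $S$, inverting $\varpi$ gives $F_*B_\tau=F_*S\otimes_SB_\tau$, which is (ii). In particular $B_\tau$ is regular. By (\ref{Orthogonal}), $B_\tau^\circ$ is integrally closed in $B_\tau$. This proves (i).

For (iii), choose $n\in\Z^3$ such that $\langle n,\cdot\rangle\le0$ on $\tau$, with equality exactly on $\tau'$. If $\tau'\ne\{0\}$, then $D_{\tau'}^\circ=D_\tau^\circ[y^{-n}]$. If $\tau'=\{0\}$, then $y^n$ is topologically nilpotent. In both cases $\fX_{\tau'}$ is the locus where $y^n$ is invertible. The product of such monomials for $\tau'$ and $\tau''$ is such a monomial for $\tau'\cap\tau''$.
\end{proof}

By Lemma \ref{Charts}, the $\fX_\tau$ glue to a connected locally Noetherian formal scheme $\fX$ with an action of $\Gamma_0$. The $I_\tau$ glue to an invariant invertible ideal of definition $\cI$.

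Choose a subgroup $\Gamma\subset\Gamma_0$ of finite index, independently of $\ell$, with two properties. First, $\gamma\equiv1\pmod{tO}$ for all $\gamma\in\Gamma$. Second, for $1\ne\gamma\in\Gamma$, no cone meets both $\sigma\setminus\{0\}$ and $\gamma\sigma\setminus\{0\}$. This is possible because $O/tO$ is finite and the fan is locally finite. Put
$$
\Gamma_e:=\{\gamma\in\Gamma:\gamma\equiv1\ (\mathrm{mod}\ t^eO)\},\qquad\fY_e:=\fX/\Gamma_e,\qquad R_e:=H^0(\fY_e,\cO).
$$
Each chart is disjoint from its other $\Gamma$-translates, and there are finitely many orbits of charts. So $\fY_e$ is a connected Noetherian formal scheme, and $\fX\to\fY_e$ is a local isomorphism. The map $\fY_e\to\fY_1$ is a torsor under $\Gamma/\Gamma_e$. This is a $p$-group, since it embeds in $(1+tO)/(1+t^eO)$.

\begin{lemma}\label{Ample}
The closed subscheme $E\subset\fY_e$ defined by $\cI$ is proper over $\F_p$ of dimension $2$, and $\cI/\cI^2$ is ample on it.
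\end{lemma}

\begin{proof}
For a ray $\rho$ of a cone $\tau$, the elements of $B_\tau^\circ$ of negative degree on $\rho$ form a prime ideal $\fp_\rho$. By (\ref{Orthogonal}), the intersection of these ideals over the rays of $\tau$ is the radical of $I_\tau$. For fixed $\rho$, they define a closed subscheme $E_\rho$ of $\fX$, covered by the charts with $\tau\supset\rho$. By the choice of $\Gamma$, each $E_\rho$ embeds as a closed subscheme of $E$, and finitely many of them cover $E$. So it suffices to prove the assertions for $E_\rho$, and we may assume that $\rho\subset\sigma$.

Write $x_b^n:=\prod x_{b_i}^{n_i}$. On every cone $\tau\supset\rho$, this monomial has degree $p^h\langle n,\cdot\rangle$. The $x_b^n$ with $\langle n,\cdot\rangle\le0$ on $\tau$ and $\langle n,\cdot\rangle=0$ on $\rho$ span a subring of $B_\tau^\circ/\fp_\rho$. These subrings are the coordinate rings of the standard charts of the complete toric surface $Z_\rho$ whose fan is the star of $\rho$.

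By the proof of Lemma \ref{Charts}, the ring $B_\tau^\circ/\fp_\rho$ is finite over the span of the monomials in the $\ell$-th roots belonging to a translate of $b$, and the faces of $\tau$ are cut out by such monomials. By (\ref{Change}), a power of each such monomial equals some $x_b^n$, up to a constant and a factor $1+\eta$ with $\eta$ topologically nilpotent. So the subrings define a finite surjective morphism $E_\rho\to Z_\rho$.

For the same reason, a power of $\cI$ is generated, on each maximal cone containing $\rho$, by the monomial $x_b^n$ whose degree there is a fixed negative multiple of $\psi$. Its restriction to $E_\rho$ is thus pulled back from a toric line bundle on $Z_\rho$. Since $\psi$ is the minimum of its linear pieces, each of these generators is a global section of that bundle. By Lemma \ref{Fan}(i), its nonvanishing locus is exactly its own affine chart. Hence the bundle is ample.
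\end{proof}

Now take $w$ in the interior of $\sigma$, with coordinates independent over $\Q$, and form $K$ with these weights. The embedding in the proof of Lemma \ref{Charts} extends to an embedding of $S$-algebras $B_\sigma\subset K$.

\begin{proposition}\label{Cusp}
Restriction to the chart $\fX_\sigma$ embeds the rings $R_e$ in $K$ as an additive tower, and the semigroup $\Sigma$ of this tower generates $L$.
\end{proposition}

\begin{proof}
We first algebraize $\fY_e$. By Lemma \ref{Ample}, $H^1(E,\cI^j/\cI^{j+1})=0$ for all large $j$. So for large $j$, every section of $\cI^j/\cI^{j+1}$ lifts to $\cI^j$. By graded Noether normalization, there are then $j\ge1$ and $f_1,f_2,f_3\in H^0(\fY_e,\cI^j)$ that generate $\cI^j$. They make $\fY_e$ a proper formal scheme over $A:=\F_p[[f_1,f_2,f_3]]$.

A proper formal scheme over $A$ with a line bundle that is ample on the closed fiber is the completion of a projective $A$-scheme, on which the bundle is ample. Completion then identifies coherent sheaves and their cohomology \cite[4.1.5, 5.1.4, 5.4.5]{EGA}. We obtain a connected projective $A$-scheme $Y_e$, and an ample invertible ideal $I$ with $I^j=(f_1,f_2,f_3)\cO_{Y_e}$.

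Every closed point $z$ of $Y_e$ lies in $E$. The completion $\widehat\cO_z$ of its local ring is the completion of some $B_\tau^\circ$ at a maximal ideal, so it is normal. Hence $Y_e$ is normal and integral of dimension $3$, and $R_e=H^0(Y_e,\cO)$ is a complete normal local domain, finite over $A$. The ample bundle $I$ is trivial off $E$, so $Y_e$ is finite over the punctured spectrum of $A$. It follows that $Y_e\setminus E\cong U_e$ and $\dim R_e=3$.

The map $R_e\to B_\sigma^\circ$ is injective, because $R_e\to\widehat\cO_z$ is. A power of the maximal ideal of $R_e$ maps into $I_\sigma$. The torsor $\fY_e\to\fY_1$ algebraizes to a torsor $Y_e\to Y_1$ under $\Gamma/\Gamma_e$. This proves conditions (a) and (b) of Definition \ref{Tower}.

For (c), note that $H^0(\fY_e,\cI^{-j})=H^0(Y_e,I^{-j})$ lies between $R_e$ and $H^0(U_e,\cO)=R_e$ for all $j\ge0$. Thus $R_e$ is the ring of all $\Gamma_e$-invariant compatible families $(f_\tau)$ with $f_\tau\in B_\tau$. By Lemma \ref{Charts}(ii), $G_e$ acts on each $B_\tau$, compatibly with restriction. If $\gamma=1+t^ea\in\Gamma_e$, then
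$$
\gamma(x_i)=x_i+x_{aa_i}^{p^e},
$$
so $\gamma$ commutes with $G_e$. Hence $G_e$ acts on $R_e$, compatibly with its action on $K$.

The maps $\Spec\widehat\cO_z[1/\varpi]\to U_e$ are flat and jointly surjective. Since $Y_e$ is $F$-finite, the base change of $F^e:U_e\to U_e$ along such a map is the morphism $F^e$ of $\Spec\widehat\cO_z[1/\varpi]$. Since $B_\tau^\circ$ is $F$-finite, $x_1,x_2,x_3$ are a $p$-basis of $\widehat\cO_z[1/\varpi]$. The action obtained by base change is the one defined by this $p$-basis, as the two agree on $R_e$ and on $p^e$-th powers. So each base change is a $G_e$-torsor, and (c) follows.

Finally, by (\ref{Orthogonal}), the leading exponents of the elements of $B_\sigma^\circ$ generate $L$. Let $z$ be the closed point of $\fX_\sigma$ defined by the elements of negative degree in $K$. The map $B_\sigma^\circ\to K$ extends continuously to $\widehat\cO_z$, in which $\cO_{Y_1,z}\subset\Frac(R_1)$ is dense. So every such exponent is the leading exponent of an element of $\Frac(R_1)$, and $\Sigma$ generates $L$.
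\end{proof}

\begin{theorem}\label{CharP}
For all sufficiently large $\ell$ prime to $p(p-1)$, the ring $R_1$ admits no small Cohen-Macaulay module. It is a $3$-dimensional complete normal local domain of characteristic $p$ with a finite residue field and an isolated singularity.
\end{theorem}

\begin{proof}
Keep $\Gamma$ and $w$ fixed, and write $R_1^{(\ell)}$ and $\Delta^{(\ell)}$ to show the dependence on $\ell$. By construction $R_1^{(1)}\subset R_1^{(\ell)}$ inside $K$, so $\Delta^{(1)}\subset\Delta^{(\ell)}$. By Proposition \ref{Cusp} for $\ell=1$, the open set $\Delta^{(1)}$ is nonempty. For large $\ell$ it contains a translate of $[0,1/\ell]^3$, and then $\Delta^{(\ell)}+\ell^{-1}\Z^3=\R^3$. Now apply Theorem \ref{Criterion}.
\end{proof}

\subsection{An example arising from $p$-adic approximation}
The next argument is in the spirit of the theory of close local fields of Krasner and Deligne \cite{Deligne}. The precision that it requires does not depend on the rank of the module.

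\begin{proposition}\label{Mixed}
For every prime $p$, there is a $3$-dimensional complete normal local domain of mixed characteristic $(0,p)$, with finite residue field, that admits no small Cohen-Macaulay module.
\end{proposition}

\begin{proof}
Let $R_0$ be the ring of Theorem \ref{CharP}. By the Cohen--Gabber theorem \cite{KS}, it is finite and generically separable over a power series ring over its residue field, hence over $A_0=\F_p[[z_1,z_2,z_3]]$. Choose a primitive element $\theta_0\in R_0$, with minimal polynomial $P\in A_0[T]$ of degree $\delta$. Let $g\in(z_1,z_2,z_3)$ be a nonzero multiple of the discriminant of $P$. Then $g\in(P,P')$ and $gR_0\subset A_0[\theta_0]$. Choose finitely many $Q_i\in A_0[T]$ such that the $Q_i(\theta_0)/g$ generate the $A_0$-module $R_0$.

Lift $g$, $P$ and the $Q_i$ to $\Z_p[[z_1,z_2,z_3]]$, keeping $g$ without constant term and $P$ monic. We use the same letters for the lifts. Fix $c\ge\max\{\delta,3\}$, and put
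$$
A:=\Z_p[[z_1,z_2,z_3]]/(p-g^c).
$$
This is a regular local ring of dimension $3$. Since $A/pA=A/g^cA=A_0/g^cA_0$ has dimension $2$, it has mixed characteristic. Let $\theta$ be a root of $P$ in an algebraic closure of $\Frac(A)$, and let $R$ be the integral closure of $A$ in $\Frac(A)(\theta)$. We show that $R$ is the required ring.

Write the characteristic polynomial of multiplication by $Q_i$ on $A_0[T]/(P)$ as $X^\delta+\sum_js_jX^{\delta-j}$. Since $Q_i(\theta_0)/g$ is integral, $g^j$ divides $s_j$. As $c\ge\delta$, the same divisibilities hold over $A$. Hence $Q_i(\theta)/g\in R$.

Suppose that $R$ has a small Cohen-Macaulay module. It is free over $A$, and $\theta$ acts on it by a matrix $\Theta\in\Mat_n(A)$ with $P(\Theta)=0$ and $Q_i(\Theta)\equiv0\pmod g$. Choose $\Theta_0\in\Mat_n(A_0)$ with the same reduction modulo $g^c$. The ring
$$
\Lambda:=A_0[\Theta_0][1/g]\cap\Mat_n(A_0)
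$$
is commutative and finite over $A_0$, and $P(\Theta_0)=g^c\xi$ with $\xi\in\Lambda$. Since $g\in(P,P')$, some multiple of $P'(\Theta_0)$ lies in $g(1+g\Lambda)$. So $\zeta P'(\Theta_0)=g$ for some $\zeta\in\Lambda$. Taylor expansion gives
$$
P(\Theta_0+g^{c-1}\zeta Z)=g^c\big(\xi+Z+g^{c-2}Z^2H(Z)\big)\qquad\text{with }H\in\Lambda[Z].
$$
As $c\ge3$ and $\Lambda$ is $g$-adically complete, the right side has a zero in $\Lambda$. We obtain $\Theta_1\in\Mat_n(A_0)$ with $P(\Theta_1)=0$ and $\Theta_1\equiv\Theta_0\pmod g$. In particular $Q_i(\Theta_1)\equiv0\pmod g$. So the homomorphism $A_0[\theta_0][1/g]\to\Mat_n(A_0)[1/g]$ with $\theta_0\mapsto\Theta_1$ takes $R_0$ into $\Mat_n(A_0)$. This makes $A_0^n$ a small Cohen-Macaulay $R_0$-module, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
By Cohen's structure theorem, $B$ is finite over a subring $A'$ of the form $k[[z_1,\ldots,z_d]]$ or $W[[z_2,\ldots,z_d]]$, where $k$ is a field and $W$ is a Cohen ring. Accordingly, let $A\subset A'$ be $\F_p[[z_1,z_2,z_3]]$ or $\Z_p[[z_2,z_3]]$. Let $R$ be the ring of Theorem \ref{CharP} or of Proposition \ref{Mixed}, viewed as a finite extension of $A$. Choose a finite extension of $\Frac(A')$ that contains $B$ and a copy of the $A$-algebra $R$, and let $B'$ be the integral closure of $A'$ in it. This is a module-finite normal local domain extension of $B$.

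A small Cohen-Macaulay $B'$-module would be $A'$-free, and so would give an $A$-algebra map $R\to\Mat_n(A')$ with $n\ge1$. The local map $A\to A'$ is flat with geometrically regular closed fiber, and $A$ is excellent. Such a map is regular by \cite{Andre}, hence a filtered colimit of smooth maps by \cite{Popescu}. So there is an $A$-algebra map $R\to\Mat_n(\Lambda)$, where $\Lambda$ is a smooth $A$-algebra that maps to $A'$. The closed fiber of $\Lambda$ is nonempty, so it has a point over a finite field. By smoothness and completeness, this point lifts to a map $\Lambda\to A''$, where $A''$ is a finite \'etale local $A$-algebra. Then $(A'')^n$ is a nonzero $R$-module that is finite and free over $A$. This contradicts the choice of $R$.

For the last assertion, take $B=k[[z_1,\ldots,z_d]]$ or $B=W(k)[[z_2,\ldots,z_d]]$.
\end{proof}

\subsection{An example arising from Abelian surfaces}
For Theorem \ref{Algebra}, we take a hypersurface section of a $4$-dimensional cone of the type considered in \cite[\S3.3]{ST}. The obstruction is an infinite Artin--Schreier--Witt tower, which corresponds to the slope zero case of Bhatt's obstruction \cite{Bhatt}.

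\begin{proof}[Proof of Theorem \ref{Algebra}]
Small Cohen-Macaulay modules and algebras pass in both directions between $R$ and $R[[z]]$, so we may assume that $d=3$.

Let $\cX$ be the square of an elliptic curve over $V$ with ordinary reduction. Let $\cL$ be a very ample line bundle on $\cX$, and let $(X,L)$ be the closed fiber. Put $T:=\bigoplus_{n\ge0}H^0(\cX,\cL^n)$, and let $\widehat T$ be its completion at $(\pi)+T_+$. Since $H^1(X,L^n)=0$ for $n\ge1$, the ring $T/\pi T$ is the section ring of $(X,L)$. So $\widehat T$ has dimension $4$ and depth at least $3$. By Bertini's theorem, choose $f\in T_1$ that cuts out a smooth connected curve $Z\subset X$. Put
$$
R:=\widehat T/(\pi-f).
$$
This ring has dimension $3$ and depth at least $2$.

The punctured spectrum $U$ of $R$ misses the locus defined by $T_+$, so it maps to $\cX$. The base change to $R$ of $\Spec_{\cX}(\bigoplus_{n\ge0}\cL^n)\to\Spec T$ is proper, and is an isomorphism over $U$. Its completed local rings at closed points have the form $V[[z_1,z_2,s]]/(\pi-\varphi s)$ with $\varphi\in V[[z_1,z_2]]$, and these are regular. So $U$ is regular, and $R$ is a normal domain by Serre's criterion. It is flat over $V$, because $\dim R/\pi R=2$.

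Choose a line bundle $\mathcal P$ on $\cX$ whose reduction $P$ is nontrivial of finite order prime to $p$. Then $H^1(X,P\otimes L^n)=0$ for all $n\in\Z$. Thus $M:=\bigoplus_nH^0(\cX,\mathcal P\otimes\cL^n)$ reduces modulo $\pi$ to the $3$-dimensional Cohen-Macaulay module $\bigoplus_nH^0(X,P\otimes L^n)$. It follows that $M\otimes_TR$ is a small Cohen-Macaulay $R$-module of rank one.

Suppose that $R'$ is a small Cohen-Macaulay $R$-algebra. Restriction of sections to the generic point of $Z$ gives a map $R\to k(Z)[[s]]$. Its kernel $\fp$ satisfies $\dim R/\fp=2$, and
$$
k(Z)\subset\Frac(R/\fp)\subset k(Z)((s)).
$$
Choose a prime of $R'$ over $\fp$, and let $D$ be the normalization of the quotient by it. This is a $2$-dimensional complete normal local domain with residue field $k$.

Since $X$ is ordinary, it has a tower of connected \'etale $\Z/p^n$-covers $X_n\to X$, and the tower lifts to $\cX$. Fix $n$. The group $\Z_p$ acts by translation on the module of polynomial functions $\Z_p\to\Z_p$ of degree less than $p^n$. This action is unipotent in the basis $\binom xj$, and modulo $p$ it is the regular representation of $\Z/p^n$. By descent modulo the powers of $\pi$ and the existence theorem, it defines a vector bundle $\cW$ on $\cX$ which is an iterated extension of copies of $\cO_{\cX}$. On $X$, this bundle is the direct image of $\cO_{X_n}$, and its last quotient map $\cW\to\cO_{\cX}$ restricts to a nonzero scalar multiple of the trace.

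Since $H^1(U,\widetilde{R'})=0$, the element $1\in R'$ lifts to $H^0(U,\widetilde{R'}\otimes\cW|_U)$. Pull back $X_n\to X$ to the punctured spectrum of $D$, and let $D_n$ be the ring of functions on the resulting torsor. It is a finite torsion-free $D$-algebra, and we have just seen that it has an element of trace $1$. If a maximal ideal of $D_n$ had a nontrivial stabilizer, that $p$-group would act trivially on the residue field $k$, and every trace would lie in the ideal. So $\Z/p^n$ permutes the maximal ideals freely. As $D$ is complete, $D_n$ has at least $p^n$ direct factors, and the torsor splits over $\Frac(D)$.

On the other hand, the preimage of $Z$ in $X_n$ is a smooth ample divisor, so it is irreducible. The torsor is therefore connected over $k(Z)((s))$, hence over $\Frac(R/\fp)$. This gives $p^n\le[\Frac(D):\Frac(R/\fp)]$ for every $n$, which is impossible.
\end{proof}

The ring of Theorem \ref{CharP} is $F$-finite, so it has a lim Cohen-Macaulay sequence by \cite{BHM}, although it has no small Cohen-Macaulay module. Our arguments do not decide whether the ring of Proposition \ref{Mixed} has such a sequence. In particular, they leave open the following question from \cite{AC1}.

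\begin{Problem}
Does every $3$-dimensional complete local domain of mixed characteristic admit a lim Cohen-Macaulay sequence?
\end{Problem}

\end{document}
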